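\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amssymb,mathrsfs,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}
\title[Scaling Limits of the East Model]{Scaling Limits of the Low-Temperature East Model: Disproof of the Aldous--Diaconis Wave Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
At low density $q$, the East model has a metastable state for every arrangement of well-separated particles. Aldous and Diaconis conjectured in 2002 that, with space scaled by $q$ and time by the relaxation time, the stationary model converges to a point process whose particles emit waves at positive rates, each wave instantly resampling an interval. In this article, we disprove this conjecture and establish a corrected statement.

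First, we prove that scaling limits exist along subsequences, and that each is a stochastically continuous reversible Markov process with Poisson marginals and a spectral gap. The proof combines local flatness of resolvent solutions with a compactness condition. Second, we prove that no limit has waves: a particle with a macroscopic gap on its left disappears within time $t$ with probability smaller than every power of $t$. The same estimate shows that doubling the length separates the relaxation times at every scale below $1/q$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Results}

A metastable system is usually summarized by a Markov process on the set of its wells. The resolvent approach \cite{LMS} derives this reduction from the flatness of resolvent solutions on each well; recent applications include \cite{KLee,MV}. Kim and Lee \cite{KL} extended it to countably many wells. They observed that flatness need not be uniform over the wells, provided that a compactness condition reduces the problem to finitely many of them.

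In large systems, the wells may fill out a continuum, as for the condensate of the zero-range process \cite{AGL}. In the East model of glassy dynamics \cite{JE}, they are expected to be indexed by all locally finite subsets of a half-line. In this article, we carry the idea of \cite{KL} over to this model and settle a conjecture of Aldous and Diaconis \cite{AD} about its scaling limit.

\subsection{Review on the East model}

\subsubsection{The model and its relaxation time}

Fix $q\in(0,1)$ and let $\N:=\{1,2,\dots\}$. A configuration is a set $\eta\subset\N$ of occupied sites, or \emph{particles} (the vacancies of the physics literature). In addition, site $0$ is permanently occupied. Each $x\in\N$ has an independent rate-one Poisson clock, and each ring carries an independent Bernoulli$(q)$ coin. A ring at $x$ is \emph{legal} if $x-1$ is occupied. At a legal ring, $x$ becomes occupied or empty according to the coin.

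This defines the \emph{East process} $\{\eta(t)\}_{t\ge0}$, which is reversible for the Bernoulli$(q)$ product measure $\pi$. Its generator and Dirichlet form are
\[
\mathscr{L}F=\sum_{x}c_x(\pi_xF-F),\qquad \mathscr{D}(F)=\sum_x\pi(c_x\Var_xF),
\]
where $c_x$ indicates that $x-1$ is occupied, and $\pi_x,\Var_x$ act on site $x$ only. Denote by $\Pb_\eta$ the law starting from $\eta$, and by $\tau_x$ the time of the first legal ring at $x$.

The restriction to $[1,L]$ is an irreducible finite Markov chain. Let $T(L)$ be its relaxation time. Then $\theta=\theta_q:=\sup_LT(L)$ is the relaxation time of the whole process. It is finite, and by \cite{AD,CMRT},
\begin{equation}\label{eq:gap}
\lim_{q\to0}\frac{\log\theta_q}{(\log q)^2}=\frac1{2\log2}.
\end{equation}
This is the only result on the East model that we use without proof.

The dynamics on scales much shorter than $1/q$ has been studied in detail. Faggionato, Martinelli, Roberto and Toninelli \cite{FMRT12} proved that coarsening on bounded scales follows a hierarchical coalescence process. Chleboun, Faggionato and Martinelli \cite{CFM14} proved that, for $L$ of order $q^{-\gamma}$ with $\gamma<1$, the ratio $T(\lambda L)/T(L)$ diverges like a power of $1/q$ if $\lambda$ is large enough. They obtained $\lambda=2$ for $\gamma<1/2$. They also proved that $T(a/q)$ and $T(b/q)$ are comparable for fixed $a,b>0$, contrary to the separation assumed in \cite{SE}. The conjecture below concerns this last scale.

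\subsubsection{The Aldous--Diaconis conjecture}

Let $\Omega$ be the Polish space of sequences $g=(g_i)_{i\ge1}$ of positive numbers with infinite sum, endowed with the product topology. We identify $g$ with the point set $\{g_1,g_1+g_2,\dots\}$, and call $g_i$ the \emph{left gap} of the $i$-th point. Let $\Pi$ be the law of the unit Poisson process, under which the gaps are independent standard exponentials. For the stationary East process, define
\[
X_q(t):=q\,\eta(\theta_qt)\in\Omega .
\]
The conjecture \cite{AD} (see also \cite{FMRT13,CFM14}) asserts that $X_q$ converges as $q\to0$ to a process $X$ with the following two properties.
\begin{itemize}
\item At each time, $X(t)$ has law $\Pi$.
\item Each particle, including the one at the origin, emits \emph{waves} at a positive rate depending on their length. A wave of length $\ell$ from $x$ replaces the content of $(x,x+\ell]$ by a fresh unit Poisson process.
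\end{itemize}

We isolate one consequence of this description. Suppose that the origin emits waves of length at least $b$ at rate at least $\rho>0$. After the first such wave, the content of $(0,b]$ is Poisson and independent of $X(0)$. It remains so, since the dynamics in $(0,b]$ is autonomous and preserves the Poisson law. Thus the conjectured limit satisfies the following.

\medskip
\noindent\textbf{Condition $\mathfrak{W}$} (Waves). There exist $b,\rho>0$ such that, for all $t>0$ and Borel $A\subset\Omega$,
\[
\Pb\big[X(0)\in A,\ X(t)\cap(0,b]=\emptyset\big]\ge(1-e^{-\rho t})\,e^{-b}\,\Pi(A).
\]

\subsection{Novelty of the article}

\subsubsection{Main result: Markovian limits without waves}

We prove that Condition $\mathfrak W$ fails. To remove a particle, activity must cross the empty interval on its left. We bound the probability of crossing a block uniformly over the history of its left boundary, so the bounds for consecutive blocks can be multiplied. A fixed fraction of a macroscopic interval still needs a time of order $\theta_q$. Hence a crossing within time $t\theta_q$ has probability $O(t^k)$ for every $k$, whereas waves would give order $t$.

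We also prove that $X_q$ has nondegenerate Markovian limits. To our knowledge, neither result was known.

\subsubsection{Method: resolvent approach with a continuum of wells}

The Markov property is delicate because a particle never moves. Its exact lattice position is preserved for a time of order $\theta_q$, and could act as a hidden variable in the limit. We exclude this by showing that the solution of
\[
(1-\theta_q\mathscr L)F_q=G_q ,
\]
for a macroscopic observable $G_q$, barely changes when one gap is lengthened by $o(1/q)$ sites. As in \cite{KL}, flatness is required only locally, here for one gap at a time, and a compactness condition reduces the problem to finitely many gaps. The theorems of \cite{KL} do not apply directly, since they need a countable index set and a candidate generator. Instead, we use the two conditions to make the resolvents relatively compact, and construct the limit from them.

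\subsection{Scaling limits}

The first main result reads as follows.

\begin{thm}\label{t:limit}
Every sequence $q\to0$ has a subsequence along which the finite-dimensional distributions of $X_q$ converge to those of an $\Omega$-valued process $X$. Every such limit is a stationary Markov process with marginal $\Pi$. Its transition operators $(P_t)_{t\ge0}$ form a strongly continuous self-adjoint semigroup on $L^2(\Pi)$, and
\[
\|P_tG-\Pi(G)\|_{L^2(\Pi)}\le e^{-t}\,\|G-\Pi(G)\|_{L^2(\Pi)} .
\]
\end{thm}

The proof of Theorem \ref{t:limit} is given in Section \ref{sec4}.

\begin{rem}
We do not prove that the limit is independent of the subsequence, and we do not give a formula for its generator. The next results apply to every limit.
\end{rem}

\subsection{Absence of waves}

For $\epsilon,t\in(0,1)$, define
\[
\psi_\epsilon(t):=\exp\Big\{-\exp\Big((1-\epsilon)\sqrt{2\log2\,\log(1/t)}\Big)\Big\}.
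\]
Note that $\psi_\epsilon(t)=o(t^k)$ as $t\to0$ for every $k$.

\begin{thm}\label{t:wave}
For all $a>0$ and $\epsilon\in(0,1)$, there exists $t_0>0$ such that the following hold for $0<t\le t_0$.
\begin{enumerate}
\item We have
\[
\limsup_{q\to0}\,\sup_{x,\eta}\,\Pb_\eta[\tau_x\le t\theta_q]\le\psi_\epsilon(t),
\]
where the supremum runs over $x\ge a/q$ and $\eta$ with no particle in $(x-a/q,x)$.
\item Let $X$ be any limit in Theorem \ref{t:limit}, and let $b>0$. The probability that some point of $X(0)\cap(0,b)$ with left gap larger than $a$ is absent from $X(t)$ is at most $b\,\psi_\epsilon(t)$.
\end{enumerate}
\end{thm}

\begin{cor}\label{c:AD}
The Aldous--Diaconis conjecture is false: no subsequential limit of $X_q$ satisfies Condition $\mathfrak W$. Moreover, if $\theta_q$ is replaced by any other time scale, no stochastically continuous subsequential limit in the sense of finite-dimensional distributions satisfies Condition $\mathfrak W$.
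\end{cor}

\begin{rem}
Theorem \ref{t:wave} also excludes every variant of the conjecture in which an isolated particle is removed at a positive rate, whatever the rule for refilling the interval. On the other hand, Theorem \ref{t:limit} shows that the limits are not frozen.
\end{rem}

\subsection{Time scale separation}

The estimate behind Theorem \ref{t:wave} also controls the shorter scales.

\begin{thm}\label{t:sep}
There is a universal constant $c>0$ such that, for $q\le1/2$ and $1\le L\le1/q$,
\begin{equation}\label{eq:double}
T(2L)\ge c\,(qL)^{-1/2}\,T(L).
\end{equation}
Moreover, for every $\epsilon>0$ and all sufficiently small $\delta>0$,
\begin{equation}\label{eq:two}
\frac{(1-\epsilon)(\log\delta)^2}{4\log2}\le\liminf_{q\to0}\log\frac{\theta_q}{T(\lfloor\delta/q\rfloor)}\le\limsup_{q\to0}\log\frac{\theta_q}{T(\lfloor\delta/q\rfloor)}\le\frac{(1+\epsilon)(\log\delta)^2}{2\log2}.
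\end{equation}
\end{thm}

\begin{rem}
By \eqref{eq:double}, the value $\lambda=2$ in the separation theorem of \cite{CFM14} is admissible for every $\gamma<1$. The last inequality in \eqref{eq:two} follows from known block arguments; the new part is the first one.
\end{rem}

The proofs of Theorems \ref{t:wave} and \ref{t:sep} and of Corollary \ref{c:AD} are given in Section \ref{sec3}.

\section{Preliminaries}\label{sec2}

\subsection{Decomposition into two families}

We split the process into the descendants of a left part and of a right part of the initial configuration. The construction is related to the distinguished particle of \cite{AD} and to the front process of \cite{Blo,GLM}.

Let $\alpha\subset\N$ be finite, let $x_*:=\max(\alpha\cup\{0\})$, and let $\beta\subset\N\cap(x_*,\infty)$. Take two independent systems $\mathscr C,\mathscr C'$ of clocks and coins.
\begin{itemize}
\item The \emph{left family} $\xi(t)$ is the East process started from $\alpha$ and driven by $\mathscr C$. For $y>x_*$, let $\tau(y)$ be the time of its first legal ring at $y$.
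\item The \emph{right family} $\zeta(t)$ starts from $\beta$ and follows the East rule with $\mathscr C'$, without the particle at the origin. Thus $\mathscr C'$ never updates its leftmost particle. Instead, the leftmost particle, located at $y$ say, is removed at time $\tau(y)$.
\end{itemize}
A legal ring of $\xi$ at $y+1$ requires an earlier one at $y$. Hence $\tau(\cdot)$ is strictly increasing, and the removal rule is well defined.

\begin{lem}\label{l:fam}
The union $\xi(t)\cup\zeta(t)$ is an East process started from $\alpha\cup\beta$. For every $y>x_*$, it has a legal ring at $y$ at time $\tau(y)$.
\end{lem}

\begin{proof}
Let $y(t):=\min\zeta(t)$, with $\min\emptyset:=\infty$. This function is nondecreasing, and $\tau(y(t))>t$ whenever $y(t)<\infty$. Thus $\xi(t)$ lies strictly to the left of $y(t)$.

Form a new system of clocks and coins which at time $t$ uses $\mathscr C$ on sites $x\le y(t-)$ and $\mathscr C'$ on sites $x>y(t-)$. The choice is predictable, so the new system has the same law as $\mathscr C$. The discarded rings are illegal in their own families. A retained ring is legal for its family exactly when it is legal for the union. Away from $y(t-)$, it clearly has the East effect on the union. A legal ring at $y(t-)$ removes this site from $\zeta$ and adds it to $\xi$ according to the coin, which is again the East rule. Hence the union is the East process driven by the new system.

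Finally, just before time $\tau(y)$, the leftmost particle of $\zeta$ is not to the left of $y$. So the ring at $y$ at time $\tau(y)$ is retained, and it is legal.
\end{proof}

\subsection{Relaxation time and first legal ring}

The next two lemmas are close to results of \cite{CFM14,CFM16}. We include proofs, as we need the precise statements.

Let $\mathscr L_{L-1}$ be the generator on $[1,L-1]$, and consider the self-adjoint operator $A_L:=-\mathscr L_{L-1}+c_L$ on functions of these sites. By the Feynman--Kac formula,
\[
\Pb_\eta[\tau_L>t]=(e^{-tA_L}1)(\eta).
\]
By the Perron--Frobenius theorem, the smallest eigenvalue $\lambda_L$ of $A_L$ is simple, with a positive eigenfunction $\varphi_L$. We normalize it by $\varphi_L(\emptyset)=1$.

\begin{lem}\label{l:eig}
We have $T(L)=1/\lambda_L$, and this is nondecreasing in $L$. Moreover, $\varphi_L\le1$ and
\begin{equation}\label{eq:tail}
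\Pb_\emptyset[\tau_L>t]\le(1-q)^{-L}e^{-t/T(L)} .
\end{equation}
\end{lem}

\begin{proof}
As $t\to\infty$, the quantity $e^{\lambda_Lt}\,\Pb_\eta[\tau_L>t]$ converges to a positive multiple of $\varphi_L(\eta)$. Lemma \ref{l:fam} with $\alpha=\emptyset$ gives $\Pb_\eta[\tau_L>t]\le\Pb_\emptyset[\tau_L>t]$, so $\varphi_L\le1$. Under $\Pb_\emptyset$ the times $\tau_L$ increase with $L$, so $\lambda_L$ is nonincreasing.

Let $H_i$ be the space of functions $F$ of the sites in $[1,i]$ with $\pi_iF=0$. The mean-zero functions of the sites in $[1,L]$ form the orthogonal sum of $H_1,\dots,H_L$. On $H_i$, the operator $-\mathscr L$ acts as $A_i$ in the first $i-1$ variables and as the identity in the last one. Hence the spectral gap on $[1,L]$ is $\min_{i\le L}\lambda_i=\lambda_L$.

Finally, $(1-q)^{L-1}\Pb_\emptyset[\tau_L>t]\le\pi(e^{-tA_L}1)\le e^{-\lambda_Lt}$, which gives \eqref{eq:tail}.
\end{proof}

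\begin{lem}\label{l:block}
For $\ell\ge1$ and $r:=1-(1-q)^\ell$, we have $\theta_q\le2\,\theta_r\,T(2\ell)$. Consequently, for every $\epsilon>0$ and all sufficiently small $\delta>0$,
\begin{equation}\label{eq:comp}
\limsup_{q\to0}\frac{\theta_q}{T(\lfloor\delta/q\rfloor)}\le\exp\Big\{\frac{(1+\epsilon)(\log\delta)^2}{2\log2}\Big\}.
\end{equation}
\end{lem}

\begin{proof}
Divide $[1,n\ell]$ into consecutive blocks $B_1,\dots,B_n$ of length $\ell$. Put $\hat c_1:=1$, and for $i\ge2$ let $\hat c_i$ indicate that $B_{i-1}$ contains a particle. Consider the chain which resamples $B_i$ from $\pi$ at rate $\hat c_i$.

The orthogonal decomposition in the previous proof applies to this chain as well. Thus its gap is the smallest, over $i\le n$, of the exponential decay rates for the time of the first legal ring at $B_i$. The indicators of nonempty blocks form an East process of density $r$ with the same legal rings. Hence this gap is at least $1/\theta_r$, that is,
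\[
\Var_\pi F\le\theta_r\sum_{i=1}^n\pi(\hat c_i\Var_{B_i}F)
\]
for every function $F$ of the sites in $[1,n\ell]$.

For $i\ge2$, on $\{\hat c_i=1\}$, condition on the leftmost particle $z$ of $B_{i-1}$ and on the sites outside $(z,i\ell]$. The sites in $(z,i\ell]$ remain Bernoulli$(q)$, and the conditional mean of $\Var_{B_i}F$ is at most $\Var_{(z,i\ell]}F$. Since $z$ is occupied, the Poincar\'e inequality on $(z,i\ell]$ yields
\[
\pi(\hat c_i\Var_{B_i}F)\le T(2\ell)\sum_{x\in B_{i-1}\cup B_i}\pi(c_x\Var_xF).
\]
The same bound holds for $i=1$ with $B_0:=\emptyset$. Summing over $i$ gives $T(n\ell)\le2\theta_rT(2\ell)$, and we let $n\to\infty$.

For \eqref{eq:comp}, take $\ell=\lfloor\lfloor\delta/q\rfloor/2\rfloor$. Then $r\to1-e^{-\delta/2}$, which lies in $(\delta/3,\delta/2)$ for small $\delta$. It remains to apply \eqref{eq:gap} to $\theta_r$.
\end{proof}

\section{Proofs of Theorems \ref{t:wave} and \ref{t:sep}}\label{sec3}

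Both theorems rest on the following estimate.

\begin{prop}\label{p:cross}
Let $k,L\ge1$ and $x\ge kL$. If $\eta$ has no particle in $(x-kL,x)$, then
\[
\Pb_\eta[\tau_x\le t]\le\Big(\frac{72\,t}{(1-q)^L\,T(L)}\Big)^k\qquad\text{for all}\quad t>0 .
\]
\end{prop}

We first derive the theorems from it.

\begin{proof}[Proof of Theorem \ref{t:wave}]
(1) Set
\[
k:=\Big\lceil\exp\Big((1-\epsilon)\sqrt{2\log2\,\log(1/t)}\Big)\Big\rceil,\qquad\delta:=a/k,\qquad L:=\lfloor\delta/q\rfloor .
\]
As $t\to0$, we have $(\log\delta)^2/(2\log2)\sim(1-\epsilon)^2\log(1/t)$. Since $(1+\epsilon/2)(1-\epsilon)<1$, the bound \eqref{eq:comp} with $\epsilon/2$ gives $\limsup_q\theta_q/T(L)\le t^{-(1-\epsilon)}$ for small $t$. By Proposition \ref{p:cross}, the limit superior in the theorem is at most $(72\,e^{\delta}t^\epsilon)^k$. For small $t$, this is at most $e^{-k}\le\psi_\epsilon(t)$.

(2) The event in question is an open subset of $\Omega^2$. For $(X_q(0),X_q(t))$, it requires a legal ring by time $t\theta_q$ at an initial particle $x<b/q$ with left gap larger than $a/q$. The mean number of initial particles below $b/q$ is at most $b$. A union bound, part (1) and the portmanteau theorem finish the proof.
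\end{proof}

\begin{proof}[Proof of Corollary \ref{c:AD}]
Let $X$ be a subsequential limit on a time scale $\theta_q'$. Passing to a further subsequence, assume that $\theta_q'/\theta_q\to\kappa\in[0,\infty]$.

Suppose that $\kappa<\infty$, which includes the case $\theta'_q=\theta_q$. Fix $b>0$ and let $A:=\{b/2<g_1<b\}$, so that $\Pi(A)>0$. The argument for Theorem \ref{t:wave}-(2), with $a=b/2$, gives
\[
\Pb\big[X(0)\in A,\ X(t)\cap(0,b]=\emptyset\big]\le b\,\psi_{1/2}\big((\kappa+1)t\big)=o(t)
\]
as $t\to0$. This contradicts Condition $\mathfrak W$.

If $\kappa=\infty$, the definition of $\theta_q$ implies that $X(0)$ and $X(t)$ are independent for every $t>0$. Both have law $\Pi$, so $X$ is not stochastically continuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sep}]
Since $T$ is nondecreasing, it suffices to prove \eqref{eq:double} for $qL\le1/66$. The bounds $q\le1/2$ and $qL\le1$ imply $(1-q)^L\ge1/4$. Let $s:=\sqrt{qL}\,T(L)/288$. Proposition \ref{p:cross} with $k=2$ gives
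\[
\Pb_\emptyset[\tau_{2L}\le s]\le qL .
\]
By stationarity of $\pi$, for every $t\ge0$,
\[
\Pb_\emptyset\big[\eta(t)\cap[1,2L-1]\ne\emptyset\big]\le\frac{2qL}{(1-q)^{2L}}\le32\,qL .
\]
By the Markov property at time $js$, a legal ring at $2L$ occurs during $(js,(j+1)s]$ with probability at most $33\,qL$. Take $n:=\lfloor1/(66qL)\rfloor\ge1/(132qL)$. Then, by \eqref{eq:tail},
\[
\tfrac12\le\Pb_\emptyset[\tau_{2L}>ns]\le16\,e^{-ns/T(2L)} .
\]
Thus $T(2L)\ge ns/\log32$, which is \eqref{eq:double}.

The last inequality in \eqref{eq:two} is \eqref{eq:comp}. For the first, apply \eqref{eq:double} to the lengths $2^j\lfloor\delta/q\rfloor$ with $0\le j\le m:=\lfloor\log_2(1/\delta)\rfloor$. This gives
\[
\log\frac{\theta_q}{T(\lfloor\delta/q\rfloor)}\ge\sum_{j=0}^m\Big(\log c+\frac12\log\frac1{2^j\delta}\Big)=\frac{(\log\delta)^2}{4\log2}-O\Big(\log\frac1\delta\Big).\qedhere
\]
\end{proof}

\subsection{Crossing one block}

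For a permanently occupied boundary, a bound linear in $t$ appears in \cite{CFM14}. We need it for an arbitrary boundary history. This does not follow by comparison of paths, because an empty boundary can prolong the life of particles on its right. We therefore compare Dirichlet forms.

\begin{lem}\label{l:one}
Run the East rule on $[1,L]$, with the state of site $0$ given by a deterministic path having finitely many jumps in bounded time intervals. If $[1,L-1]$ is initially empty, then
\[
\Pb[\tau_L\le t]\le\frac{72\,t}{(1-q)^L\,T(L)} .
\]
\end{lem}

\begin{proof}
The case $L=1$ is clear since $T(1)=1$. Let $L\ge2$, and let $Y(s)$ be the configuration on $[1,L-1]$, now started from $\pi$. At each time, its generator is either $\mathscr L_{L-1}$ or the same operator with the update of site $1$ omitted. Both are reversible for $\pi$, with Dirichlet form at most $\mathscr D$.

Write $\varphi=\varphi_L$. By Lemma \ref{l:eig},
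\begin{equation}\label{eq:energy}
\mathscr D(\varphi)+\pi(c_L\varphi^2)=\lambda_L\,\pi(\varphi^2)\le1/T(L).
\end{equation}
Suppose that $Y(0)=\emptyset$ and $\tau_L\le t$. Since $\varphi(\emptyset)=1$, one of the following occurs.
\begin{itemize}
\item We have $|\varphi(Y(s))-\varphi(Y(0))|\ge1/2$ for some $s\le t$. By Lemma \ref{l:LZ}, this has probability at most $72\,t\,\mathscr D(\varphi)$.
\item A legal ring occurs at $L$ at a time $s\le t$ with $\varphi(Y(s))\ge1/2$. The clock at $L$ is independent of $Y$, and $Y(s)$ has law $\pi$. So the mean number of such rings is at most $4t\,\pi(c_L\varphi^2)$.
\end{itemize}
By \eqref{eq:energy}, $\Pb[Y(0)=\emptyset,\ \tau_L\le t]\le72\,t/T(L)$. Dividing by $\Pb[Y(0)=\emptyset]\ge(1-q)^L$ proves the lemma.
\end{proof}

\subsection{Crossing several blocks}

\begin{proof}[Proof of Proposition \ref{p:cross}]
Let $z_j:=x-kL+jL$ for $0\le j\le k$. Since $(z_0,x)$ is initially empty,
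\[
\{\tau_x\le t\}\subset\bigcap_{j=1}^k\{\tau_{z_j}\le t\}.
\]
Condition on all clocks and coins at sites up to $z_{j-1}$. This determines $\tau_{z_1},\dots,\tau_{z_{j-1}}$ and the whole path of site $z_{j-1}$. The block $(z_{j-1},z_j]$ then evolves as in Lemma \ref{l:one}. Applying that lemma for $j=k,k-1,\dots,1$ gives the result.
\end{proof}

\section{Proof of Theorem \ref{t:limit}}\label{sec4}

Let $f:[0,\infty)\to[0,\infty)$ be Lipschitz and vanish on $[R,\infty)$. Define
\begin{equation}\label{eq:G}
G(X):=\exp\Big\{-\sum_{x\in X}f(x)\Big\}\qquad\text{and}\qquad G_q(\eta):=G(q\eta).
\end{equation}
Let $F_q$ solve the resolvent equation $(1-\theta\mathscr L)F_q=G_q$. Thus
\begin{equation}\label{eq:rep}
F_q(\eta)=\Ex_\eta[G_q(\eta(\mathfrak e))]\in[0,1],
\end{equation}
where $\mathfrak e$ is an independent exponential time of mean $\theta$.

We introduce three pieces of notation.
\begin{itemize}
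\item For $i\ge1$ and $k\ge0$, the configuration $S_{i,k}\eta$ is obtained by lengthening the $i$-th gap of $\eta$ by $k$ sites. That is, the $i$-th and all later particles are shifted by $k$.
\item $F_q^{(m)}$ is the conditional expectation of $F_q$ under $\pi$ given the first $m$ gaps.
\item $\mathcal B(R,u)$ is the event that some site of $[1,R/q]$ which is occupied at time $0$ or at time $u$ is empty at some time in $[0,u]$.
\end{itemize}
The theorem follows from three propositions. They play the roles of the resolvent, compactness and non-instantaneity conditions of \cite{KL}.

\begin{prop}[Condition $\mathfrak R$]\label{p:R}
For every $i\ge1$,
\[
\lim_{\delta\to0}\limsup_{q\to0}\max_{0\le k\le\delta/q}\|F_q\circ S_{i,k}-F_q\|_{L^1(\pi)}=0 .
\]
\end{prop}

\begin{prop}[Condition $\mathfrak K$]\label{p:K}
For all $m\ge1$ and $q$, we have $\|F_q-F_q^{(m)}\|_{L^1(\pi)}\le R/m$.
\end{prop}

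\begin{prop}[Condition $\mathfrak N$]\label{p:N}
For every $R>0$,
\[
\lim_{\sigma\to0}\limsup_{q\to0}\sup_{u\le\sigma\theta}\Pb_\pi[\mathcal B(R,u)]=0 .
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:limit}]
Fix a sequence $q\to0$. Let $h:=-\log(1-q)$. For $g\in\Omega$, let $\iota_qg$ be the lattice configuration with gaps $\lceil g_i/h\rceil$. The map $\iota_q$ sends $\Pi$ to $\pi$, so $J_qF:=F\circ\iota_q$ is an isometry from $L^2(\pi)$ into $L^2(\Pi)$. Since $q\,\iota_qg\to g$, every bounded continuous $G$ on $\Omega$ satisfies
\begin{equation}\label{eq:disc}
\|J_q^*G-G_q\|_{L^2(\pi)}\le\|G-J_qG_q\|_{L^2(\Pi)}\to0,\qquad\text{where}\quad G_q(\eta):=G(q\eta).
\end{equation}

\emph{Step 1: Compactness of the resolvents.} Take $G$ as in \eqref{eq:G} and fix $m$. Define on $\mathbb R^m$
\[
w_q(g):=e^{-(g_1+\dots+g_m)}\,(J_qF_q^{(m)})(g)\,\mathbf 1\{g\in(0,\infty)^m\}.
\]
Adding $v>0$ to $g_i$ increases $\lceil g_i/h\rceil$ by $\lfloor v/h\rfloor$ or $\lceil v/h\rceil$. For $i\le m$, conditioning on the first $m$ gaps commutes with $S_{i,k}$. Therefore
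\[
\|w_q(\cdot+ve_i)-w_q\|_{L^1(\mathbb R^m)}\le2v+\sum_{k\in\{\lfloor v/h\rfloor,\lceil v/h\rceil\}}\|F_q\circ S_{i,k}-F_q\|_{L^1(\pi)} .
\]
By Proposition \ref{p:R}, this tends to zero as $q\to0$ and then $v\to0$. Translations are continuous at each single $w_q$, so the convergence as $v\to0$ is uniform along our sequence. Also, all $w_q$ are dominated by one integrable function.

By the Kolmogorov--Riesz theorem, $(w_q)$ is relatively compact in $L^1(\mathbb R^m)$. Equivalently, $(J_qF_q^{(m)})$ is relatively compact in $L^1(\Pi)$. By Proposition \ref{p:K}, so is $(J_qF_q)$. Being uniformly bounded, this sequence is also relatively compact in $L^2(\Pi)$.

\emph{Step 2: The limiting semigroup.} Consider the self-adjoint operators
\[
U_q:=J_q(1-\theta\mathscr L)^{-1}J_q^*,\qquad0\le U_q\le1 .
\]
Countably many functions of the form \eqref{eq:G} span a dense subspace of $L^2(\Pi)$. By Step 1, \eqref{eq:disc} and a diagonal argument, $U_q$ converges strongly along a subsequence to a self-adjoint operator $U$ with $0\le U\le1$.

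For $t>0$, the function $\chi_t(r):=e^{-t(1/r-1)}$, with $\chi_t(0):=0$, is continuous on $[0,1]$. By polynomial approximation,
\begin{equation}\label{eq:semi}
P_t^q:=J_qe^{t\theta\mathscr L}J_q^*=\chi_t(U_q)\longrightarrow\chi_t(U)=:P_t\qquad\text{strongly}.
\end{equation}
Put $P_0:=I$. Then $(P_t)$ is a self-adjoint semigroup. From $P_t^q$ it inherits positivity, the identity $P_t1=1$, and the decay estimate stated in the theorem.

For $G$ as in \eqref{eq:G}, we have $G_q(\eta(t\theta))=G_q(\eta(0))$ outside $\mathcal B(R,t\theta)$. Hence
\[
\|P_tG-G\|^2\le2\langle G,G-P_tG\rangle=\lim_{q}\Ex_\pi\big[(G_q(\eta(t\theta))-G_q(\eta(0)))^2\big]\le\limsup_q\Pb_\pi[\mathcal B(R,t\theta)] .
\]
By Proposition \ref{p:N} and density, the semigroup is strongly continuous.

\emph{Step 3: Convergence of the process.} Let $G^0,\dots,G^n$ be bounded and continuous on $\Omega$, and let $t_0<\dots<t_n$. The map $J_q$ is multiplicative and $J_q^*J_q=I$. Thus the Markov property, \eqref{eq:disc} and \eqref{eq:semi} give
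\[
\Ex\Big[\prod_{j=0}^nG^j(X_q(t_j))\Big]\longrightarrow\Pi\Big(G^0\,P_{t_1-t_0}\big(G^1\cdots P_{t_n-t_{n-1}}G^n\big)\Big).
\]
The joint laws are tight because their marginals converge to $\Pi$. So they converge, and Kolmogorov's extension theorem provides a process $X$ with the limiting laws. The last display identifies $X$ as a stationary Markov process with semigroup $(P_t)$. Finally, any subsequential limit of $X_q$ is obtained in this way along a further subsequence.
\end{proof}

It remains to prove the three propositions.

\subsection{Compactness and non-instantaneity conditions}

\begin{proof}[Proof of Proposition \ref{p:K}]
The dynamics on $[1,R/q]$ is autonomous, so $F_q$ depends only on $\eta\cap[1,R/q]$. Thus $F_q=F_q^{(m)}$ unless this interval contains at least $m$ particles. By Markov's inequality, that has probability at most $R/m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:N}]
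By reversibility, $\Pb_\pi[\mathcal B(R,u)]$ is at most twice the probability that some initial particle in $[1,R/q]$ has a legal ring by time $u$. Let $L:=\lfloor\delta/q\rfloor$. The mean number of these particles with left gap smaller than $L$ is at most $(1+R)\delta$. For the others we use Proposition \ref{p:cross} with $k=1$. Hence, for $u\le\sigma\theta$,
\[
\Pb_\pi[\mathcal B(R,u)]\le2(1+R)\delta+\frac{144\,R\,\sigma\theta}{(1-q)^L\,T(L)} .
\]
By \eqref{eq:comp}, it suffices to let $q\to0$, then $\sigma\to0$, and then $\delta\to0$.
\end{proof}

\subsection{Resolvent condition}

Here we prove Proposition \ref{p:R}. Lengthening a gap only delays the removals in the right family. We show that these delays are short and usually leave no trace.

Fix $i$ and $1\le k\le\delta/q$, and write $n:=\lfloor R/q\rfloor$. Sample $\eta$ from $\pi$. Let $\alpha$ consist of its first $i-1$ particles, and put $\beta:=\eta\setminus\alpha$. Given $\alpha$, the set $\beta$ is a Bernoulli$(q)$ subset of $(x_*,\infty)$.

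Construct $\xi$, $\tau(\cdot)$ and $\zeta$ as in Section \ref{sec2}. Define $\zeta'$ like $\zeta$, from the same $\beta$ and $\mathscr C'$, except that a leftmost particle at $y$ is removed at time $\tau(y+k)$. By Lemma \ref{l:fam}, applied with $\mathscr C'$ and with its translate by $k$,
\[
\xi(t)\cup\zeta(t)\qquad\text{and}\qquad\xi(t)\cup(\zeta'(t)+k)
\]
are East processes started from $\eta$ and $S_{i,k}\eta$, respectively.

Let $\mathcal E$ be the event that $\zeta(\mathfrak e)$ and $\zeta'(\mathfrak e)$ differ on $[1,n]$. Outside $\mathcal E$, the values of $G_q$ at the two configurations at time $\mathfrak e$ differ by at most $\mathrm{Lip}(f)\,\delta\,|\zeta(\mathfrak e)\cap[1,n]|$. The first process is stationary, so this cardinality has mean at most $R$. By \eqref{eq:rep},
\begin{equation}\label{eq:red}
\|F_q\circ S_{i,k}-F_q\|_{L^1(\pi)}\le\mathrm{Lip}(f)\,R\,\delta+\Pb[\mathcal E].
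\end{equation}

Let $y_1<y_2<\cdots$ be the successive leftmost particles of $\zeta$. Define
\[
s_j:=\tau(y_j),\qquad s_j':=\tau(y_j+k),\qquad s_0=s_0':=0 .
\]
Let $Z^j$ be the process which equals $\zeta$ before time $s_j$ and then continues with $\mathscr C'$ without ever removing $y_j$. Let $\mathscr G_j$ be the $\sigma$-field generated by $\alpha$, $\mathscr C$ and $y_1,\dots,y_j$, for $j\ge0$.

\begin{lem}\label{l:stat}
For $j\ge1$, given $\mathscr G_j$, the process $\{(Z^j(s_{j-1}+t)-y_j)\cap\N\}_{t\ge0}$ is a stationary East process. Given $\mathscr G_0$, the set $\{y_1,y_2,\dots\}$ is a Bernoulli$(q)$ subset of $(x_*,\infty)$.
\end{lem}

\begin{proof}
The gap $y_1-x_*$ is geometric and independent of $\mathscr G_0$, and the first assertion is clear for $j=1$. Assume it for $j$. The time $s_j$ is $\mathscr G_j$-measurable. So, given $\mathscr G_j$, the configuration $Z^j(s_j)$ to the right of $y_j$ is Bernoulli$(q)$ and independent of the later rings of $\mathscr C'$. Its first particle is $y_{j+1}$. Thus $y_{j+1}-y_j$ is geometric and independent of $\mathscr G_j$, and given $\mathscr G_{j+1}$ the configuration to the right of $y_{j+1}$ is still Bernoulli$(q)$. Both assertions follow by induction.
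\end{proof}

We call an index $j\ge1$ \emph{regular} if the following hold:
\begin{enumerate}
\item[(a)] $y_{j+1}>y_j+k$, so that $s_j'<s_{j+1}$;
\item[(b)] in $Z^j$, the site $y_{j+1}$ is occupied throughout $[s_j,s_j']$, and the interval $(y_j,y_{j+1})$ is empty at time $s_j'$.
\end{enumerate}

\begin{lem}\label{l:couple}
If $1,\dots,j$ are regular, then $\zeta'=\zeta$ on the time interval $[s_j',s_{j+1})$.
\end{lem}

\begin{proof}
For $j=0$, neither process has had a removal. Assume the claim for $j-1$. At time $s_{j-1}'<s_j$, both processes equal $Z^j$. Since $\zeta'$ keeps $y_j$ until time $s_j'$, it equals $Z^j$ on $[s_{j-1}',s_j')$.

During $[s_j,s_j']$, the site $y_{j+1}$ is occupied in $\zeta$ by (a), and in $Z^j$ by (b). These two processes agree on $[y_{j+1},\infty)$ at time $s_j$ and use the same clocks. So they agree there throughout $[s_j,s_j']$.

At time $s_j'$, the particle $y_j$ is removed from $\zeta'$. By (b), what remains is $\zeta(s_j')$. The two processes then coincide until the next removal, at time $s_{j+1}$.
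\end{proof}

\begin{proof}[Proof of Proposition \ref{p:R}]
Fix $\sigma>0$ and consider the events
\begin{align*}
\mathcal E_1&:=\{\mathfrak e\in[s_j,s_j')\text{ for some }j\},\\
\mathcal E_2&:=\{s_j\le\mathfrak e\text{ and }s_j'-s_j>\sigma\theta\text{ for some }j\},\\
\mathcal E_3&:=\{\text{some }j\text{ with }y_j\le n\text{ and }s_j'-s_j\le\sigma\theta\text{ is not regular}\}.
\end{align*}
We claim that $\mathcal E\subset\mathcal E_1\cup\mathcal E_2\cup\mathcal E_3$. Suppose that none of the three events occurs. Let $j$ be the largest index with $y_j\le n$ and $s_j\le\mathfrak e$, with $j=0$ if there is none. Then $1,\dots,j$ are regular and $s_j'\le\mathfrak e$. If $\mathfrak e<s_{j+1}$, Lemma \ref{l:couple} gives $\zeta'(\mathfrak e)=\zeta(\mathfrak e)$. Otherwise $y_{j+1}>n$. By the same lemma, $y_{j+1}$ is the leftmost particle of both processes at time $s_j'$, so both are empty on $[1,n]$ from then on. This proves the claim.

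By Lemma \ref{l:stat} and the monotonicity of $\tau(\cdot)$, the total discounted delay is bounded by a telescoping sum:
\[
\Ex\Big[\sum_{j\ge1}\big(e^{-s_j/\theta}-e^{-s_j'/\theta}\big)\,\Big|\,\mathscr G_0\Big]=q\sum_{y>x_*}\big(e^{-\tau(y)/\theta}-e^{-\tau(y+k)/\theta}\big)\le qk\le\delta .
\]
Since $\mathfrak e$ is an independent exponential time of mean $\theta$, we deduce that
\[
\Pb[\mathcal E_1]\le\delta\qquad\text{and}\qquad\Pb[\mathcal E_2]\le\frac{\delta}{1-e^{-\sigma}} .
\]

To estimate $\mathcal E_3$, condition on $\mathscr G_j$, which determines $y_j$ and $u:=s_j'-s_j$. Property (a) fails with probability at most $qk\le\delta$. By Lemma \ref{l:stat}, the process $Z^j$, viewed from site $y_j$ and time $s_j$, is a stationary East process. For any $R'>0$, property (b) holds if this process initially has a particle in $[1,R'/q]$ and $\mathcal B(R',u)$ does not occur for it. Since $\sum_j\Pb[y_j\le n]\le R$,
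\[
\Pb[\mathcal E_3]\le R\Big(\delta+(1-q)^{\lfloor R'/q\rfloor}+\sup_{u\le\sigma\theta}\Pb_\pi[\mathcal B(R',u)]\Big).
\]
Insert the three bounds into \eqref{eq:red}; none of them depends on $k$. Let $q\to0$, $\delta\to0$, $\sigma\to0$ and $R'\to\infty$, in this order. By Proposition \ref{p:N}, the right-hand side of \eqref{eq:red} tends to zero.
\end{proof}

\appendix
\section{A Maximal Inequality for Time-Dependent Reversible Chains}

The following is the forward--backward martingale argument of Lyons and Zheng \cite{LZ}, applied to a time-dependent generator.

\begin{lem}\label{l:LZ}
Let $Y$ be a Markov chain on a finite set whose generator $\mathscr L_s$ is piecewise constant in $s$. Assume that every $\mathscr L_s$ is reversible for $\pi$, with Dirichlet form at most $\mathscr D$, and that $Y(0)$ has law $\pi$. Then, for every function $\varphi$ and $t>0$,
\[
\Ex\Big[\sup_{s\le t}\big(\varphi(Y(s))-\varphi(Y(0))\big)^2\Big]\le18\,t\,\mathscr D(\varphi).
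\]
\end{lem}

\begin{proof}
The reversed process $\hat Y(s):=Y((t-s)-)$, with $Y(0-):=Y(0)$, is a Markov chain with generator $\mathscr L_{t-s}$ and marginal $\pi$. Thus
\begin{align*}
M_s&:=\varphi(Y(s))-\varphi(Y(0))-\int_0^s\mathscr L_u\varphi(Y(u))\,{\rm d}u,\\
\hat M_s&:=\varphi(\hat Y(s))-\varphi(\hat Y(0))-\int_0^s\mathscr L_{t-u}\varphi(\hat Y(u))\,{\rm d}u
\end{align*}
are martingales in their respective filtrations. Both have second moment at most $2t\,\mathscr D(\varphi)$ at time $t$. At every continuity time $s\le t$ of $Y$,
\[
2\big(\varphi(Y(s))-\varphi(Y(0))\big)=M_s-(\hat M_t-\hat M_{t-s}).
\]
By Doob's inequality, the $L^2$ norm of the supremum of the absolute value of the right-hand side is at most $(2+4)\sqrt{2t\,\mathscr D(\varphi)}$. Dividing by two and squaring proves the lemma.
\end{proof}

\end{document}
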